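\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}

\title{Rational points of a pfaff curve:\\ an exponent independent of the order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the graph of a nonalgebraic pfaffian function, over any interval, has $O((\log H)^2\log\log H)$ rational points of height at most $H$. The implied constant depends only on the order and degree of the function. When the two coordinates have heights at most $H_1$ and $H_2$, the estimate is $O(\log H_1\log H_2\log\log (H_1H_2))$, and here the exponents of $\log H_1$ and $\log H_2$ are best possible.

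\medskip\noindent
\textbf{2020 Mathematics Subject Classification:} 11G99 (11J81, 03C64, 14P15)
\end{abstract}

\section{Introduction}

Pila \cite{P1} proved that a nonalgebraic pfaff curve has at most $\exp(5\sqrt{\log H})$ rational points of height $\le H$, once $H$ is large in terms of the order and degree of the curve. In \cite{P2} he replaced this by a power of $\log H$. Bounds of that shape have since been found for implicitly defined curves by Jones and Thomas \cite{JT}, and in all dimensions by Binyamini, Novikov and Zak \cite{BNZ} in their proof of Wilkie's conjecture; see also \cite{BCN}.

In these results the exponent of $\log H$ grows with the order of the pfaffian chain. For curves, the order enters twice: in the number of pieces into which the curve is cut, and in the number of points at which a piece meets an auxiliary algebraic curve. This paper removes the order from the exponent in both places.

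\begin{definition}
(\cite{GV,Kh}) Real analytic functions $f_1,\dots,f_r$ on an open interval $I$, bounded or not, form a \emph{pfaffian chain} of order $r$ and degree $\alpha\ge1$ if
\[
f_j'=g_j(x,f_1,\dots,f_j)\qquad(1\le j\le r)
\]
for real polynomials $g_j$ of degree $\le\alpha$. If $F$ is a real polynomial of degree $\le\beta$, where $\beta\ge1$, then $f=F(x,f_1,\dots,f_r)$ is a \emph{pfaffian function} of order $r$ and degree $(\alpha,\beta)$. Its graph over a subinterval of $I$ is a \emph{pfaff curve} of the same order and degree. The curve is \emph{nonalgebraic} if no nonzero polynomial vanishes on it.
\end{definition}

\begin{definition}
Let $H(\cdot)$ be the absolute multiplicative Weil height, so that $H(p/q)=\max(|p|,|q|)$ for coprime integers $p,q$. For $X\subset\RR^2$, let $N_k(X;H_1,H_2)$ be the number of $(x,y)\in X$ with
\[
[\QQ(x,y):\QQ]\le k,\qquad H(x)\le H_1,\qquad H(y)\le H_2 .
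\]
Put $N(X,H)=N_1(X;H,H)$.
\end{definition}

\begin{theorem}\label{main}
There is a constant $c=c(r,\alpha,\beta)$ such that every nonalgebraic pfaff curve $X$ of order $r$ and degree $(\alpha,\beta)$ satisfies
\[
N(X,H)\le c\,(\log H)^2\log\log H\qquad(H\ge3).
\]
More generally, for all $k\ge1$ and $H_1,H_2\ge3$,
\begin{equation}\label{two}
N_k(X;H_1,H_2)\le c\,k^4\,\log H_1\,\log H_2\,\log\big(k\log (H_1H_2)\big).
\end{equation}
\end{theorem}

The coefficients of the chain are arbitrary real numbers, and nothing is assumed about the ends of the curve. Unlike the constant in \cite{P1}, ours has not been made explicit. The exponent $2$ was known for particular functions, such as $\zeta$ on $(2,3)$ (Masser \cite{Ma}), and for a compact transcendental analytic arc along an unspecified sequence of heights (Surroca \cite{Su}).

The curve $y=2^x$ has $N_1(X;m,2^m)\ge m$. So the exponent of $\log H_2$ in \eqref{two} cannot be lowered, even at the price of raising those of the other factors. The curve $y=\log_2x$ shows the same for $\log H_1$. On the diagonal $H_1=H_2$, however, the best one could hope for is $N(X,H)=O(\log H)$, and we neither prove nor disprove this. Already a bound $o((\log H)^2)$ would contain a case of the four exponentials conjecture; see \ref{rem}.

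One of the two ingredients of the proof is the following zero estimate.

\begin{theorem}\label{bez}
Let $X$ be as in \ref{main}, and let $P\in\RR[x,y]$ be nonzero, of degree $\le a$ in $x$ and $\le b$ in $y$, where $a,b\ge1$. Then $P$ has at most $c'(r,\alpha,\beta)\,ab$ zeros on $X$.
\end{theorem}

This is sharp up to the constant, since any $ab$ points lie on such a curve. Khovanskii's theorem gives $O(d^{r+1})$ for $P$ of degree $d$; for chains of order one see also \cite{BJS}. Our proof runs Khovanskii's Rolle argument along the algebraic curve. Koiran, Portier and Tavenas \cite{KPT} worked along the algebraic curve in a similar way to bound its intersections with a sparse curve.

The other ingredient is the Main Lemma \ref{cover}. It says that, to precision $e^{-n}$, a pfaff curve is essentially covered by $O(\log n)$ holomorphic charts. Coverings by analytic charts that omit a small set go back to Yomdin \cite{Yo}. Logarithmic coordinates are combined with holomorphic ones in \cite{BCN}, for functions built from $\exp$, $\log$ and subanalytic functions. For a general chain we have no such formulae, and we work directly with the differential equations. This occupies \S\S2--4. Theorem \ref{bez} is proved in \S5 and Theorem \ref{main} in \S6.

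\section{Admissible functions}

Fix integers $m\ge1$ and $\alpha\ge2$. A \emph{system} consists of an open interval $I$ and real analytic functions $y_1,\dots,y_m$ on $I$ with
\[
y_j'=g_j(y_1,\dots,y_j),
\]
where the $g_j$ are real polynomials of degree $\le\alpha$. A pfaffian chain becomes a system when the function $x$ is placed in front of it. Along with a system we take a large integer $n$ and a vector $\theta\in\RR^p$, which lists the coefficients of the $g_j$, the numbers $n$ and $e^n$, and a fixed number of further real parameters. We call all this \emph{the data}.

An \emph{admissible function of level $j$}, where $0\le j\le m$, is
\[
u(x)=\Phi(\theta,y_1(x),\dots,y_j(x))
\]
with $\Phi:\RR^{p+j}\to\RR$ semialgebraic, not necessarily continuous. A \emph{case} is a condition $(\theta,y_1(x),\dots,y_m(x))\in S$ with $S$ semialgebraic. We regard $\Phi$ and $S$ as fixed while the data vary. \emph{Throughout \S\S2--4, the words ``constant'' and ``bounded'' mean independently of the data.} The letter $C$ denotes a constant that may change from line to line. Undefined quotients and powers are given the value $0$.

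\begin{lemma}\label{fin}
(a) The set where a given case holds is a union of boundedly many points and intervals.

(b) Outside boundedly many points, an admissible function is analytic and its derivative agrees with an admissible function of the same level.

(c) If $u,v,w$ are admissible, then $\{u\ne0\}$ is a union of boundedly many points and intervals on each of which the sign of $v\log|u|+w$ does not vary.
\end{lemma}

\begin{proof}
By Khovanskii's theorem \cite{Kh,GV}, a polynomial in $y_1,\dots,y_m$ either vanishes identically on $I$ or has a number of zeros bounded in terms of $m$, $\alpha$ and its degree. This gives (a).

For (b), partition $\RR^{p+j}$ into finitely many semialgebraic analytic submanifolds on which $\Phi$ is analytic \cite{BCR}. On each of them, differentiate $\Phi$ along the vector field $\sum_{i\le j} g_i\,\partial/\partial y_i$ at the points where this field is tangent to the submanifold, and take $0$ elsewhere. The result is semialgebraic. It gives $u'$ on every open interval that is mapped into a single submanifold. Now apply (a).

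For (c), only the set where $v\ne0$ needs attention. There $\log|u|+w/v$ has an admissible derivative outside boundedly many points, so it is monotone on each of boundedly many pieces.
\end{proof}

We write $u'$ also for the admissible function in (b), and put $u^\dagger=u'/u$.

We shall use the preparation theorem of Lion and Rolin \cite{LR} in its semialgebraic form. This is the main theorem of Miller \cite{Mi}, applied to the Weierstrass system of algebraic analytic functions.

\begin{proposition}\label{prep}
Let $\Phi(\mathbf v,y)$ be a semialgebraic function on $\RR^l\times\RR$. This space is a finite union of semialgebraic sets $S$ on each of which either $\Phi$ is a semialgebraic function of $\mathbf v$ alone, or $y\ne a(\mathbf v)$ and
\[
\Phi=b(\mathbf v)\,|y-a(\mathbf v)|^{q}\,U(\psi_1,\dots,\psi_d),\qquad
\psi_i=b_i(\mathbf v)\,|y-a(\mathbf v)|^{q_i}.
\]
Here $a,b,b_i$ are semialgebraic, $q,q_i\in\QQ$, the map $\psi$ is bounded on $S$, and $U$ is analytic and nowhere zero on a neighbourhood of the closure of $\psi(S)$.
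\end{proposition}

The next definition keeps track of subdivisions. For $x_0\in\RR$ and $s>0$ we always write
\[
J=[x_0-s,x_0+s],\qquad D=\{x\in\mathbb C:|x-x_0|\le s\}.
\]

\begin{definition}\label{typ}
A statement about $(x_0,s)$ holds \emph{typically} if there is a constant $c$ with the following property. For all data with $n\ge c$ there are a set $Z\subset\RR$ of at most $c$ points and a $1$-Lipschitz function $\rho:\RR\to[1/(cn),n]$ such that
\begin{equation}\label{gauge}
\int_W\frac{dx}{\rho(x)}\le c\log n\quad\text{for every interval $W$ of length $n$},
\end{equation}
and such that $J\subset I$ and the statement is true whenever
\[
x_0\in I,\qquad \dist(x_0,Z)\ge1,\qquad n^{-2}\le s\le\rho(x_0).
\]
\end{definition}

Three observations will be used repeatedly.

First, finitely many typical statements hold typically together: take the union of the sets $Z$ and the minimum of the functions $\rho$.

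Second, a typical statement also holds typically for $(x_0,Ms)$, for any constant $M\ge1$: divide $\rho$ by $M$. So to prove something typically on $D$ or $J$, it is enough to prove it typically on the concentric disc or interval of radius $s/M$. We call this \emph{rescaling}.

Third, $J$ typically avoids any given set $Z$ of boundedly many points: add the finite ends of $I$ to $Z$ and take $\rho=\frac12\min(n,\max(1,\dist(x,Z)))$. By adding more points, $J$ typically avoids any given union of boundedly many intervals of bounded length. In particular, by \ref{fin}, a given case typically holds everywhere or nowhere on $J$, and a given admissible function is typically analytic on $J$.

\begin{lemma}\label{real}
Let $u$ be admissible, $B\ge1$ an integer and $0<\eta\le1$. Put $L=2+\big|\log|u|\big|$. Typically the following hold at all points of $J$ where $u\ne0$.

(a) $|u^\dagger|\le L^2$.

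(b) If $n^{-B}\le|u|\le n^B$, then $s|u^\dagger|\le\eta$.

(c) If $e^{-Bn}\le|u|\le e^{Bn}$, then $s|u^\dagger|\le\eta L$.

(d) If $|u|\le4|u^\dagger|$, then $s|u|\le\eta$.
\end{lemma}

\begin{proof}
The function $1/L$ takes values in $(0,1/2]$, is monotone on each of boundedly many pieces, and satisfies $|(1/L)'|=|u^\dagger|/L^2$. So the set where (a) fails has bounded measure. It has boundedly many components, by \ref{fin}(c) applied to $L-|u^\dagger|^{1/2}$. Hence $J$ typically avoids it.

For (b) let $\omega=|u^\dagger|$, and for (c) let $\omega=|u^\dagger|/L$, at those points where $u$ is analytic and both (a) and the relevant hypothesis hold. Put $\omega=0$ on the rest of $\RR$. Then $\omega\le Cn$ by (a). Also $\int_\RR\omega\le C\log n$, since on each of boundedly many pieces the integral is the variation of a monotone function, $\log|u|$ or $\log L$, of size $O(\log n)$. By \ref{fin}(c), there is a nonempty set $Z$ of boundedly many points such that $\omega$ is monotone on each component of $\RR\setminus Z$. Put
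\[
\rho(x)=\min\Big(n,\ \inf_t\big(|x-t|+1/\omega(t)\big)\Big),\qquad \delta(x)=\tfrac12\dist(x,Z),
\]
the infimum being over all $t$ with $\omega(t)>0$. Then $\rho$ is $1$-Lipschitz and $\rho\ge1/(Cn)$. Considering $|t-x|>\delta(x)$ and $|t-x|\le\delta(x)$ separately gives
\[
\frac1{\rho(x)}\le\frac1n+\frac1{\delta(x)+1/(Cn)}+\omega(x-\delta(x))+\omega(x+\delta(x)).
\]
The maps $x\mapsto x\pm\delta(x)$ have slope at least $1/2$, so \eqref{gauge} follows. If $s\le\eta\rho(x_0)/2$, $t\in J$ and $\omega(t)>0$, then $1/\omega(t)\ge\rho(x_0)-s\ge s/\eta$. This proves (b) and (c).

In (d) we have $|u|\le4L^2$ by (a), so $|u|$ is at most an absolute constant. If $|u|<n^{-2}$, then $s|u|\le1/n$. Otherwise apply (b) with $B=2$ and $\eta/4$.
\end{proof}

\section{Holomorphic approximation}

A function will be called \emph{holomorphic} on a closed disc or square if it is continuous there, holomorphic inside, and real at real points.

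\begin{definition}
A function $u$ is \emph{tame} in a given case if, for every integer $B\ge1$, there is a constant $C$ for which the following is typically true. If the case holds at $x_0$ and $|u(x_0)|\le n^B$, then there is $\tilde u$, holomorphic on $D$, with
\begin{equation}\label{tame}
|u-\tilde u|\le e^{-Bn}\ \text{ on }J,\qquad |\tilde u|\le C\big(|u(x_0)|+n^{-B}\big)\ \text{ on }D .
\end{equation}
We call $\tilde u$ an \emph{approximant of order $B$}. The function $u$ is \emph{regular} in the case if it is bounded there and the same is true with the second inequality replaced by $|\tilde u|\le C$.
\end{definition}

By rescaling and Schwarz's lemma, for any constant $\eta>0$ we may require of an approximant that
\begin{equation}\label{schwarz}
|\tilde u-u(x_0)|\le\eta\big(|u(x_0)|+n^{-B}\big)\ \text{ on }D
\end{equation}
if $u$ is tame, and that $|\tilde u-u(x_0)|\le\eta$ if $u$ is regular. Powers of $n$ in the error on $J$ are harmless, as we may start from approximants of higher order. The following rules result.
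\begin{itemize}
\item Tameness and regularity may be checked after splitting a case into finitely many cases.
\item A bounded tame function is regular.
\item If $u_1,\dots,u_d$ are regular, and $U$ is analytic near a fixed compact set containing the values of $(u_1,\dots,u_d)$, then $U(u_1,\dots,u_d)$ is regular.
\item If $u$ is tame, and $v$ is regular and bounded away from zero, then $uv$ is tame.
\end{itemize}
For the third rule, extend $U$ to a complex neighbourhood of the compact set and take $\eta$ small.

\begin{proposition}\label{alltame}
Every admissible function is tame, in every case.
\end{proposition}

The proof is by induction on the level. Functions of level $0$ do not depend on $x$, so they are tame. Assume the result for the functions of level $j-1$, and call these \emph{old}. A \emph{coordinate} is a function $v=(y_j-a)/b$, where $a,b$ are old and $b\neq0$ in the case considered. Outside boundedly many points it satisfies an equation $v'=G(v)$, where $G(V)$ is a polynomial of degree $\le\alpha$ with old coefficients. We write $\partial$ for differentiation with respect to $V$.

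The following dichotomy is modelled on the distinction between immediate extensions of a Hardy field and those that enlarge its value group. The changes of coordinate after it are modelled on the Newton diagram method. See \cite{ADH} for both.

\begin{lemma}\label{dich}
Let $w$ be a coordinate, nonzero in a given case. The case splits into finitely many cases, in each of which one of the following holds:

(i) for some old $b$, the ratio $|w/b|$ lies between two positive constants;

(ii) $b|w|^q$ is tame for every old $b$ and every $q\in\QQ$.
\end{lemma}

\begin{proof}
After splitting according to the sign of $w$, write
\[
w^\dagger=g+\Sigma,\qquad \Sigma=\sum_l T_l,\qquad T_l=c_l|w|^l ,
\]
where $g$ and the $c_l$ are old, and $l$ takes the $\alpha$ values $-1,1,2,\dots,\alpha-1$. Split further so that a fixed term $T=T_i$ has the largest modulus, and so that either $T=0$ or $T\ne0$.

Suppose $T\ne0$. If $|T_l|\ge|T|/(2\alpha)$ for some $l\ne i$, then (i) holds with $b=|c_l/c_i|^{1/(i-l)}$. Otherwise $|T|/2\le|\Sigma|\le3|T|/2$. We have $T^\dagger=\kappa+i\Sigma$, where $\kappa=c_i^\dagger+ig$ is old. If $|T|/4\le|\kappa|\le2\alpha|T|$, then (i) holds with $b=|\kappa/c_i|^{1/i}$. If not, then $|T^\dagger|\ge|T|/4$ and \ref{real}(d) applies to $T$. So in all the remaining cases, including $T=0$, we typically have
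\begin{equation}\label{slow}
s\sum_l|T_l|\le1\quad\text{on }J.
\end{equation}
We deduce (ii) from this.

Put $\lambda(x)=\int_{x_0}^x\Sigma$, so that $|\lambda|\le1$ on $J$. For $u=b|w|^q$ put $u^*=ue^{-q\lambda}$. We first show that, if $|u(x_0)|\le n^B$, then typically $u^*$ has an approximant as in \eqref{tame}. If $|u|<e^{-(B+1)n}$ on $J$, take $0$. Otherwise $e^{-(B+1)n}\le|u|\le n^B$ throughout $J$, and
\[
u^*(x)=u(x_0)\exp\int_{x_0}^x\chi,\qquad \chi=b^\dagger+qg=u^\dagger-q\Sigma .
\]
The function $\chi$ is old, and $|\chi|\le n^3$ by \ref{real}(a), \eqref{slow} and $s\ge n^{-2}$. Take an approximant $\tilde\chi$ of order $B+3$. By \eqref{schwarz} and \eqref{slow},
\[
s|\tilde\chi|\le2s|\chi(x_0)|+1\le 2s|u^\dagger(x_0)|+2|q|+1\quad\text{on }D.
\]
The function $\tilde u^*=u(x_0)\exp\int_{x_0}^x\tilde\chi$ is within $e^{-Bn}$ of $u^*$ on $J$, and
\[
|\tilde u^*|\le C\,|u(x_0)|\exp\big(2s|u^\dagger(x_0)|\big)\quad\text{on }D.
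\]
If $|u(x_0)|\ge n^{-2B}$, this is at most $C|u(x_0)|$ by \ref{real}(b). Otherwise \ref{real}(c), with $\eta=1/4$, bounds it by $C|u(x_0)|^{1/2}\le Cn^{-B}$. So $\tilde u^*$ is as required.

Apply this to each $T_l$, with an arbitrary order $B'\ge2$. By \eqref{slow}, $s|\tilde T_l^*|\le C$ on $D$. Now $\lambda$ solves
\[
\lambda'=\sum_l T_l^*\,e^{l\lambda},\qquad\lambda(x_0)=0 .
\]
By Cauchy's existence theorem, the same problem with coefficients $\tilde T_l^*$ has a holomorphic solution $\tilde\lambda$ with $|\tilde\lambda|\le1$ on the disc $|x-x_0|\le s/M$, for some constant $M\ge1$. On the real diameter of this disc, Gronwall's inequality gives $|\lambda-\tilde\lambda|\le Cse^{-B'n}$. With the orders taken large enough, $\tilde u^*e^{q\tilde\lambda}$ is an approximant to $u$ on this disc. Rescaling finishes the proof.
\end{proof}

\begin{lemma}\label{zoom}
In a given case, let $v$ be a bounded coordinate and $R(V)$ a nonzero polynomial with old coefficients. Let $0<\eta<1$. The case splits into finitely many cases in each of which either $v$ is regular, or
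\[
v=a+bz,\qquad 0<|b|\le\eta,\qquad|z|\le\eta,
\]
where $a,b$ are old and $R$ has no complex zero within distance $|b|/\eta$ of $a$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a complex zero of $VR(V)$ nearest to $v$. The zeros can be listed semialgebraically in terms of the coefficients, so after splitting $a_0=\operatorname{Re}\zeta$ is old. Put $w=v-a_0$. Then $|w|\le|v-\zeta|\le|v|$. Thus $w$ and $a_0$ are bounded, and every zero of $R$ is at distance at least $|w|$ from $v$.

If $w=0$, or if \ref{dich}(ii) holds for $w$, then $v=a_0+w$ is regular. Otherwise $1/M\le|w/b_0|\le M$ for a constant $M$ and an old function $b_0$, which is then bounded. Take $b=\epsilon b_0$ with $\epsilon>0$ a small constant. Split according to the integer part $i$ of $w/(\eta b)$, which has boundedly many values, and put $a=a_0+i\eta b$. Then $|v-a|\le\eta|b|$. The distance from $a$ to any zero of $R$ is at least $|w|-|b|\ge(1/(M\epsilon)-1)|b|$, and this exceeds $|b|/\eta$ for small $\epsilon$.
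\end{proof}

In the second alternative $z$ is a coordinate and $a,b$ are bounded and old. So $v$ is regular if $z$ is.

\begin{lemma}\label{reg}
A coordinate that is bounded in a given case is regular in that case.
\end{lemma}

\begin{proof}
In this proof the constants implied by $O(\cdot)$ depend only on $\alpha$, and $\eta>0$ is small in terms of $\alpha$.

\smallskip
\emph{Step 1: a normal form.} We reduce to a coordinate $z$ with $|z|\le\eta$ whose equation
\[
z'=\ell z+\sum_{i\ne1}\gamma_iz^i
\]
typically satisfies
\begin{equation}\label{normal}
\gamma_i=O(\eta)\,\big(|\ell|+1/s\big)\quad\text{on }J\qquad(i\neq1).
\end{equation}
It is enough to arrange this for $i\ge2$. Indeed $s|z'|=O(\eta)$, by \ref{real}(b) applied to $2+z$, and the equation then gives \eqref{normal} for $i=0$.

Let $v'=G(v)$ be the equation of the given coordinate. In the case $\partial^2G=0$, divide $v$ by a large constant. Otherwise apply \ref{zoom} with $R=\partial^2G$. This reduces us to a coordinate $v_1$ with $v=a_1+b_1v_1$, $|v_1|\le\eta$ and $v_1'=G_1(v_1)$, where
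\[
\partial^2G_1(V)=b_1\,\partial^2G(a_1+b_1V)
\]
has no zero in $|V|\le1/\eta$. Put $\mu=\partial^2G_1(0)\neq0$. Factoring $\partial^2G_1$ shows that
\[
|\mu|/2\le|\partial^2G_1(V)|\le2|\mu|\qquad(V\in\mathbb C,\ |V|\le1).
\]
Now apply \ref{zoom} to $v_1$ with $R=\partial G_1+\mu^\dagger$. This reduces us to $z$ with $v_1=a+bz$, where $|a|\le2\eta$ and $|b|\le\eta$. Its equation is $z'=\big(G_1(a+bz)-a'-b'z\big)/b$. With $\nu=\mu b$ we get
\[
\ell=\partial G_1(a)-b^\dagger=R(a)-\nu^\dagger,\qquad |\gamma_i|\le|\nu|\quad(i\ge2),
\]
the inequalities by Cauchy's estimate. Since the zeros of $R$ are at distance more than $|b|/\eta$ from $a$,
\[
|\nu|/2\le|b\,\partial R(a)|\le\alpha\eta\,|R(a)|\le\alpha\eta\big(|\ell|+|\nu^\dagger|\big).
\]
Where $|\nu^\dagger|\le|\nu|$, this gives $|\nu|\le4\alpha\eta|\ell|$. Elsewhere $|\nu|\le\eta/s$ by \ref{real}(d). This proves \eqref{normal}.

In the next two steps, approximants have an arbitrary order $B\ge6$ and satisfy \eqref{schwarz}.

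\smallskip
\emph{Step 2: the case $|\ell|\le n^5$.} Put $\ell_0=\ell(x_0)$ and $\Lambda=|\ell_0|+1/s$, so that $1/n\le\Lambda\le2n^5$. Write the equation as $z'=\ell_0z+F(x,z)$. Replacing the old functions $\ell,\gamma_i$ by approximants turns $F$ into a polynomial $\tilde F$ whose coefficients are $O(\eta\Lambda)$ on $D$.

Let $x_1$ be the left end of $J$ if $\ell_0\le0$, and the right end otherwise. Let $\Omega$ be the closed square with diagonal $J$. For $x\in\Omega$ and $t$ on the segment $[x_1,x]$ we have $|e^{\ell_0(x-t)}|\le e^{-|\ell_0||x-t|/\sqrt2}$. Hence
\[
\int_{[x_1,x]}\big|e^{\ell_0(x-t)}\big|\,|dt|\le\frac{2}{\max(|\ell_0|,1/s)}\le\frac4\Lambda .
\]
It follows that the operator
\[
\phi\ \longmapsto\ z(x_1)e^{\ell_0(x-x_1)}+\int_{x_1}^xe^{\ell_0(x-t)}\tilde F(t,\phi(t))\,dt
\]
preserves the unit ball of holomorphic functions on $\Omega$, in the supremum norm, and has Lipschitz constant at most $1/2$ there. The same is true for continuous functions on $J$. By variation of constants, the operator moves $z$ by $O(ne^{-Bn})$ on $J$. So its holomorphic fixed point is within $O(ne^{-Bn})$ of $z$ on $J$. Since $\Omega$ contains the disc of radius $s/2$ about $x_0$, rescaling shows that $z$ is regular.

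\smallskip
\emph{Step 3: the case $|\ell|>n^5$.} We iterate on shrinking discs, as in Neishtadt's method \cite{Ne}. Put $\epsilon=1/\ell$. The equation reads
\[
z=\epsilon z'+F(x,z),\qquad F(x,V)=-\sum_{i\ne1}(\gamma_i/\ell)V^i .
\]
The coefficients of $F$ are old, and they are $O(\eta)$ because $1/s\le n^2$. Passing to approximants gives $|\tilde\epsilon|\le2n^{-5}$ and $|\tilde F|,|\partial\tilde F|\le1/8$ for $x\in D$ and $|V|\le1$. Likewise $|\partial F|\le1/8$ for $x\in J$ and $|V|\le 1$.

For $0\le i\le n^2$ let $D_i$ be the closed disc about $x_0$ of radius $s(1-i/(2n^2))$, with supremum norm $\|\cdot\|_i$. Successive radii differ by at least $1/(2n^4)$, so $\|\tilde\epsilon\phi'\|_i\le(4/n)\|\phi\|_{i-1}$ for holomorphic $\phi$. Define
\[
\phi_0=0,\qquad\phi_{i+1}=\tilde\epsilon\,\phi_i'+\tilde F(x,\phi_i).
\]
By induction, $\|\phi_{i+1}-\phi_i\|_i\le2^{-i-1}$ and $\|\phi_{i+1}\|_i\le1$. Thus $\phi=\phi_{n^2}$ satisfies $|\phi|\le1$ and $|\phi'|\le2n^4$ for $|x-x_0|\le s/2$. At the real points of this disc,
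\[
|\phi-\epsilon\phi'-F(x,\phi)|\le2^{-n^2}+O(n^4e^{-Bn})\le\delta:=n^5e^{-Bn}.
\]
So the real function $E=z-\phi$ satisfies $|E|\le2$ and $|\epsilon E'-E|\le|E|/8+\delta$ there. In particular $\epsilon E'/E\ge1/2$ wherever $|E|\ge4\delta$.

Suppose that $|E(x_1)|\ge4\delta$ for some real $x_1$ with $|x_1-x_0|\le s/4$. Move from $x_1$ in the direction given by the sign of $\epsilon$, which does not change on $J$. Then $\log|E|$ increases at rate at least $n^5/2$. After a distance $s/4\ge n^{-2}/4$ we reach $|E|\ge4\delta e^{n^3/8}>2$, a contradiction. Hence $|z-\phi|\le4\delta$ for real $x$ with $|x-x_0|\le s/4$, and rescaling shows that $z$ is regular.
\end{proof}

\begin{proof}[Proof of \ref{alltame}]
Let $a,b$ be old and $q\in\QQ$, and put $w=y_j-a$. We claim that $b|w|^q$ is tame in the case $w\ne0$. By \ref{dich} we may assume that $w=b_0v$, where $b_0$ is old and $|v|$ lies between positive constants. By \ref{reg} the coordinate $v$ is regular, and hence so is $|v|^q$. Therefore $b|w|^q=b|b_0|^q\cdot|v|^q$ is tame.

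Now apply \ref{prep} to any function of level $j$, with $y=y_j$. The $\psi_i$ are bounded, and tame by the claim, so they are regular. Hence $U(\psi)$ is regular and bounded away from zero, and $b|w|^qU(\psi)$ is tame.
\end{proof}

\section{The Main Lemma}

Fix admissible functions $u_1,u_2$ with $|u_1|,|u_2|\le1$. A \emph{chart} is a map $\varphi:[-1,1]\to I$ for which there are functions $\tilde u_1,\tilde u_2$, holomorphic on the disc $|\tau|\le3$, with
\[
|\tilde u_i|\le2\ \text{ on the disc},\qquad |u_i\circ\varphi-\tilde u_i|\le e^{-n}\ \text{ on }[-1,1].
\]
A set is \emph{covered} by some charts if it lies in the union of their images.

\begin{lemma}\label{cover}
There is a constant $c$ such that, for all data with $n\ge c$, the set $I\cap(-2^n,2^n)$ is covered by at most $c\log n$ charts together with at most $c$ intervals of length $2^{-n}$.
\end{lemma}

\begin{proof}
Consider a substitution $x(t)=\delta t$ or $x(t)=\xi\pm e^t$, where $\delta>0$ and $\xi\in\RR$. The functions $dx/dt,y_1(x(t)),\dots,y_m(x(t))$ form a system in $t$, with $m+1$ and $\alpha+1$ in place of $m$ and $\alpha$. If we keep $\theta$ among its parameters, the functions $u_i(x(t))$ are admissible for it. We claim that there is a constant $C_1$, independent of the substitution, with the following property.

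\begin{quote}
$(*)$ There is a set $Z$ of at most $C_1$ points such that, for every interval $W$ of length $\le n$, the points $x(t)\in I$ with $t\in W$ and $\dist(t,Z)\ge1$ are covered by at most $C_1\log n$ charts.
\end{quote}

Indeed, take $Z$ and $\rho$ from \ref{alltame} and \eqref{schwarz}, with $B=1$ and $\eta=1/2$. Every value $t_0$ of the kind described in $(*)$ gives a chart $\tau\mapsto x(t_0+\tau\rho(t_0)/3)$. Choose a maximal set of such values for which the closed intervals with centres $t_0$ and radii $\rho(t_0)/10$ are disjoint. Each interval contributes at least $2/11$ to $\int dt/\rho$, so by \eqref{gauge} there are $O(\log n)$ of them. For any other such value $t$, some chosen $t_0$ satisfies $|t-t_0|\le(\rho(t)+\rho(t_0))/10$. As $\rho$ is $1$-Lipschitz, this gives $|t-t_0|\le2\rho(t_0)/9$, and $(*)$ follows.

By a \emph{dyadic interval} we mean $[i2^l,(i+1)2^l)$ with $i,l\in\ZZ$ and $|l|\le n$. Call a dyadic interval $K$ \emph{bad} if $K\cap I$ cannot be covered by at most $C_1\log n$ charts. By $(*)$ with $x=2^lt$, there are at most $4C_1$ bad intervals of each length. Define the \emph{width} of $K$ to be the largest number of bad intervals of a single length contained in $K$. All widths are at most $4C_1$. So it suffices to prove, by induction on $w$, that if $K$ has width $\le w$ then $K\cap I$ is covered by $O_w(\log n)$ charts and $O_w(1)$ intervals of length $2^{-n}$.

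This is clear if $K$ is not bad, and in particular if $w=0$. Otherwise choose a bad $K_0\subset K$ of least length, and a point $\xi\in K_0$. Every dyadic interval containing $K_0$ is bad. So at each length at which $K$ contains bad intervals, one of them contains $\xi$. It follows that every dyadic $K'\subset K$ with $\xi\notin K'$ has width $\le w-1$.

The points within $2^{2-n}$ of $\xi$ lie in eight intervals of length $2^{-n}$. The other points of $K\cap I$ have the form $\xi\pm e^t$ with $|t|\le n$. By $(*)$ they are covered by at most $4C_1\log n$ charts, apart from those in boundedly many sets
\[
\{x\in K:\ \delta\le|x-\xi|\le e^2\delta\},\qquad 2^{2-n}\le\delta\le|K| .
\]
Each such set meets boundedly many dyadic intervals with length in $(\delta/4,\delta/2]$. These lie in $K$ and do not contain $\xi$, so the induction hypothesis applies to them.
\end{proof}

\section{Algebraic curves}

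\begin{proof}[Proof of \ref{bez}]
We may take $X$ to be the graph of $f=F(x,f_1,\dots,f_r)$ over all of $I$. The factors of $P$ not involving $y$ contribute at most $a$ zeros. The degrees in $y$ of the other factors sum to at most $b$. So we may assume that $P$ is irreducible over $\RR$, of degree exactly $b\geq1$ in $y$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, a polynomial coprime to $P$, of degree $\le ka$ in $x$ and $\le kb$ in $y$, has at most $2kab$ zeros in common with $P$, counted with intersection multiplicities.

Let
\[
\Gamma=\{(x,y)\in I\times\RR:\ P=0,\ P_y\ne0\}.
\]
Its connected components, which we call \emph{arcs}, are graphs of analytic functions over open intervals. We count them by the left ends $x_0$ of these intervals. At most $b$ arcs share a value of $x_0$. So there are at most $(a+1)b$ arcs for which $x_0$ is $\inf I$ or a zero of the leading coefficient of $P$ in $y$. Any other arc tends to a point $(x_0,y_0)$, where $y_0$ is a root of $P(x_0,y)$ of some multiplicity $\mu\ge2$. At most $\mu\le2(\mu-1)$ arcs start at this point, and $P$ and $P_y$ have intersection multiplicity at least $\mu-1$ there. This accounts for at most $4ab$ arcs. Hence there are at most $6ab$ arcs in all.

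Say that $Q\in\RR[x,y,Y_1,\dots,Y_r]$ has \emph{size} $\le k$ if it has degree $\le ka$ in $x$, degree $\le kb$ in $y$, and total degree $\le k$ in the $Y_i$. Setting $Y_i=f_i(x)$ makes $Q$ an analytic function on $\Gamma$. Let $\mathcal Z(Q)$ be the number of its isolated zeros. The derivation
\[
\Delta=P_y\frac{\partial}{\partial x}-P_x\frac{\partial}{\partial y}+P_y\sum_{i=1}^r g_i(x,Y_1,\dots,Y_i)\frac{\partial}{\partial Y_i}
\]
acts along each arc as $P_y\,d/dx$, and it raises size by at most $\alpha+1$.

Suppose that $Q$ has size $\le k$, involves no $Y_i$ with $i>j$, and has degree $\le d$ in $Y_j$. We claim that
\[
\mathcal Z(Q)\le C(\alpha,j,d,k)\,ab.
\]
We use lexicographic induction on $(j,d)$, for all $k$ at once. If $j=0$, then either $P$ divides $Q$ and $\mathcal Z(Q)=0$, or B\'ezout's theorem applies. If $j\geq1$ and $d=0$, we are in the case $(j-1,k)$. Otherwise we may write $Q=AY_j^d+Q_1$, where $A\ne0$ does not involve $Y_j$ and $Q_1$ has degree $<d$ in $Y_j$. The polynomial $\Delta Q$ involves no $Y_i$ with $i>j$, and has degree at most $d+\alpha-1$ in $Y_j$. Division with remainder in $Y_j$ gives polynomials $S,R$ with
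\[
A^\alpha\Delta Q=SQ+R,
\]
where $R$ has degree $<d$ in $Y_j$ and size bounded in terms of $k$ and $\alpha$.

On the arcs where $A$ vanishes identically, $Q=Q_1$. Removing the zeros of $A$ from the other arcs leaves at most $6ab+\mathcal Z(A)$ pieces. On each piece, let $\sigma$ be a primitive of $S/(A^\alpha P_y)$ with respect to $x$. Then
\[
\frac{d}{dx}\big(Qe^{-\sigma}\big)=\frac{Re^{-\sigma}}{A^\alpha P_y}.
\]
If $R$ vanishes identically on the piece, then $Q$ has no isolated zero there. If not, then by Rolle's theorem $Q$ has at most one more zero there than $R$. Therefore
\[
\mathcal Z(Q)\le\mathcal Z(Q_1)+2\mathcal Z(A)+\mathcal Z(R)+6ab,
\]
and the claim follows.

Take $Q=y-F(x,Y_1,\dots,Y_r)$, which has size $\le\beta$. Since $f$ is analytic and nonalgebraic, $Q$ does not vanish identically on any arc. So a zero of $P$ on $X$ is either an isolated zero of $Q$ on $\Gamma$, or one of the at most $2ab$ common zeros of $P$ and $P_y$.
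\end{proof}

\section{Pfaff curves}

As in the method of Bombieri and Pila \cite{BP}, the points in each chart will be placed on an algebraic curve. We construct the curve by the box principle, in the manner of \cite[Chapter 4]{Wa}. We also need Liouville's inequality \cite[Chapter 3]{Wa}. Let $P\in\ZZ[x,y]$ have partial degrees at most $a,b$, and let $\|P\|$ be the sum of the absolute values of its coefficients. If $[\QQ(\xi_1,\xi_2):\QQ]\le k$ and $P(\xi_1,\xi_2)\ne0$, then
\begin{equation}\label{liou}
|P(\xi_1,\xi_2)|\ge\big(\|P\|\,H(\xi_1)^aH(\xi_2)^b\big)^{-k}.
\end{equation}

\begin{proof}[Proof of \ref{main}]
It suffices to prove \eqref{two}, and we may assume that $H_1,H_2$ are large in terms of $r,\alpha,\beta$. Put $h_i=\lceil\log H_i\rceil\ge2$ and
\[
a=200k^2h_2,\qquad b=200k^2h_1,\qquad T=ah_1=bh_2,\qquad n=10kT .
\]
Then $abT=2n^2$ and $a+b\le T$, while $ab$ and $n+2+a+b$ are both at most $e^T$.

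Let $\iota(t)=t$ for $|t|\le1$ and $\iota(t)=1/t$ otherwise. The functions $u_1=\iota(x)$ and $u_2=\iota(f(x))$ are admissible for the system $x,f_1,\dots,f_r$, with the coefficients of $F$ among the parameters. The semialgebraic functions that define them depend only on $r,\alpha,\beta$, and hence so does the constant in \ref{cover}.

By \eqref{liou}, the abscissae of the points to be counted satisfy $|x|\le H_1^k<2^n$, and any two differ by at least $(2H_1^2)^{-k^2}>2^{-n}$. So each of the short intervals in \ref{cover} contains at most one of them.

Now fix a chart $\varphi$. If $P$ has partial degrees $<a$ and $<b$, and coefficients of modulus $\le e^T$, then
\[
|P(\tilde u_1,\tilde u_2)|\le ab\,e^T2^{a+b}\le M:=e^{3T}\qquad(|\tau|\le3).
\]
The $i$-th Taylor coefficient of $P(\tilde u_1,\tilde u_2)$ at $0$ thus has modulus at most $M3^{-i}$. There are more than $e^{abT}=e^{2n^2}$ such polynomials with nonnegative integer coefficients. Divide $[-M,M]$ into at most $e^{2n}$ intervals of length $\le Me^{-n}$. For some two of the polynomials, the $i$-th Taylor coefficients lie in the same interval for every $i<n$. Their difference is a nonzero $P\in\ZZ[x,y]$ with coefficients of modulus $\le e^T$, and
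\[
|P(\tilde u_1,\tilde u_2)|\le nMe^{-n}+M\sum_{i\ge n}3^{-i}\le(n+2)Me^{-n}\quad\text{on }[-1,1].
\]
Replacing $\tilde u_i$ by $u_i\circ\varphi$ changes the value by at most $(a+b)Me^{-n}$. Hence, on the image of $\varphi$,
\[
|P(u_1,u_2)|\le e^{4T-n}\le e^{-6kT}.
\]
The map $\iota$ preserves heights and fields of definition. So at a point being counted, \eqref{liou} shows that a nonzero value of $P(u_1,u_2)$ would have modulus at least $e^{-4kT}$. The value is therefore zero.

Thus the counted points with abscissa in the image of $\varphi$ lie on the four curves obtained from $P(x^{\pm1},y^{\pm1})=0$ by clearing denominators. By \ref{bez} there are $O(ab)$ of them. Summing over the charts,
\[
N_k(X;H_1,H_2)=O(ab\log n)=O\big(k^4h_1h_2\log(kh_1h_2)\big),
\]
with constants depending only on $r,\alpha,\beta$. This gives \eqref{two}.
\end{proof}

\begin{remarks}\label{rem}
\ 

1. Suppose $X$ is the graph of $f$ over a compact subinterval of $I$. Near each point, one of $x^{\pm1}$ and one of $f^{\pm1}$ are holomorphic and bounded by $2$ on a disc. So a set of charts independent of $n$ suffices, and the proof gives
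\[
N_k(X;H_1,H_2)\le c(X)\,k^4\log H_1\log H_2 .
\]
We do not know whether the last factor in \eqref{two} can be dropped in general.

2. For real irrational $\lambda$, the curve $X:\ y=x^\lambda$, $x>0$, is a nonalgebraic pfaff curve, with chain $1/x,\,x^\lambda$. Its rational points form a group. If this group has rank at least $d$, then $N(X,H)\gg(\log H)^d$. So \ref{main} bounds the rank by $2$, which is a case of the six exponentials theorem \cite{Wa}. An estimate $N(X,H)=o((\log H)^2)$ would bound the rank by $1$. That is a case of the four exponentials conjecture, going back to Alaoglu and Erd\H os \cite{AE}. It is a consequence of Schanuel's conjecture, of which a proof has recently been announced by OpenAI (see \cite[Remark 1]{La}). Nothing here depends on that announcement.
\end{remarks}

\end{document}
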